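\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}

\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Lct}{LCT}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\divi}{div}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}
\title{A short proof of the ACC for log canonical thresholds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Hacon, M\textsuperscript{c}Kernan and Xu on the
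ACC for log canonical thresholds. It needs neither the boundedness theorems for pairs of
general type nor the invariance of plurigenera.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The ground field is algebraically closed and has characteristic zero. A set of real
numbers satisfies the ACC (respectively the DCC) if it contains no infinite strictly
increasing (respectively decreasing) sequence.

Given a log canonical pair $(X,\Delta)$ and a non-zero effective $\RR$-Cartier divisor $M$,
the \textbf{log canonical threshold} $\lct(X,\Delta;M)$ is the largest real number $t$ for
which $(X,\Delta+tM)$ is log canonical. For $I\subset[0,1]$ and $J\subset\RR_{>0}$, let
$\Lct_n(I,J)$ be the set of thresholds obtained when $\dim X=n$, the coefficients of
$\Delta$ lie in $I$, and those of $M$ lie in $J$. The purpose of this paper is to give a
simpler proof of the following result, \cite[1.1]{HMX14}.

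\begin{theorem}[Hacon--M\textsuperscript{c}Kernan--Xu]\label{t_lct}
Let $n$ be a positive integer, and let $I\subset[0,1]$ and $J\subset\RR_{>0}$ be DCC sets.

Then $\Lct_n(I,J)$ satisfies the ACC.
\end{theorem}

The statement goes back to a conjecture of Shokurov \cite{Shokurov93}. Before
\cite{HMX14} it was known for threefolds \cite{Alexeev94}, for local complete
intersections \cite{EFM10}, and for bounded singularities \cite{EFM11}. It can also be
deduced from the boundedness of Fano varieties \cite{MP04}, but Birkar's proof of
boundedness \cite{Birkar19,Birkar21} uses \eqref{t_lct}.

We prove \eqref{t_lct} together with its global form, \cite[1.5]{HMX14}:

\begin{theorem}\label{t_num}
Let $n$ be a positive integer and let $I\subset[0,1]$ be a DCC set. Consider the projective
log canonical pairs $(X,\Delta)$ of dimension $n$ with coefficients in $I$ and
$K_X+\Delta\equiv0$.

Then only finitely many numbers occur as coefficients of such pairs.
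\end{theorem}

Well known arguments reduce both theorems to a statement about Fano varieties:

\begin{theorem}\label{t_fano}
Let $n$ be a positive integer and let $I\subset[0,1]$ be a DCC set. Then there is an
$\epsilon>0$ for which the following holds.

Let $X$ be a complex $\QQ$-factorial kawamata log terminal Fano variety of dimension $n$
and Picard number one, and let $(X,\Delta)$ be log canonical with coefficients in $I$. If
$K_X+\Delta$ is ample, then so is $K_X+(1-\epsilon)\Delta$.
\end{theorem}

In \cite{HMX14} these results come out of an induction on four theorems, including an
upper bound for the volume of the boundary of a numerically trivial pair and effective
birationality for all pairs of general type. That induction rests on the DCC for volumes
of log birationally bounded pairs, which is proved in \cite{HMX13} from the deformation
invariance of log plurigenera and a toroidal analysis of b-divisors. The simplest account
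we know, \cite{HMX18}, shortens the induction, but it still passes through effective
birationality and these results of \cite{HMX13}.

We prove \eqref{t_fano} directly, using none of the results just listed and no induction
on the dimension of $X$. The deepest tools are Kawamata--Viehweg vanishing and Kawamata's
subadjunction. The minimal model program enters only in the reduction of \eqref{t_lct} and
\eqref{t_num} to \eqref{t_fano}. Since we bypass the theorem on volumes and effective
birationality, \cite[1.3]{HMX14}, we do not obtain a new proof of it.

Several of the steps are borrowed. The reductions in \S\ref{s_local} and
\S\ref{s_trivial} follow \cite{Shokurov93}, \cite[\S18]{Kollaretal}, \cite{MP04} and
\cite{HMX14}. In \S\ref{s_centres} we use the method of Angehrn and Siu \cite{AS95}, see
also \cite[\S6]{Kollar97}. The idea of applying it to the first birational
anti-pluricanonical system, so as to get birationally bounded centres, is Birkar's
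\cite[\S4]{Birkar19}. The shape of the adjunction in \S\ref{s_adjunction} comes from
\cite[4.2]{HMX14}, and restrictions of Weil divisors to centres are studied in
\cite[\S3]{Birkar19}. The first two steps of \S\ref{s_bounded} adapt \cite[\S3]{HMX13}.

As far as we know, three points are new. The whole argument takes place on one centre of
bounded degree. The boundary on this centre is defined by denominators rather than by
thresholds, so that its coefficients satisfy the DCC for an elementary reason. Finally,
Dickson's lemma and the deformation invariance of \emph{numerical equivalence} replace the
DCC for volumes and the invariance of plurigenera.

\section{Description of the proof}

From now on, until \S\ref{s_theorems}, the ground field is $\CC$. We abbreviate log
canonical, kawamata log terminal and divisorially log terminal to lc, klt and dlt.

\begin{theorema}[Thresholds]\label{t_A}
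For all DCC sets $I\subset[0,1]$ and $J\subset\RR_{>0}$, the set $\Lct_n(I,J)$ satisfies the
ACC.
\end{theorema}

\begin{theorema}[Numerically trivial pairs]\label{t_B}
For every DCC set $I\subset[0,1]$, only finitely many numbers occur as coefficients of
projective lc pairs $(X,\Delta)$ of dimension at most $n$ with coefficients in $I$ and
$K_X+\Delta\equiv0$.
\end{theorema}

\begin{theorema}[A gap for Fano varieties]\label{t_C}
For every DCC set $I\subset[0,1]$ there is a constant $\gamma_0>0$, depending only on $n$
and $I$, such that if
\begin{enumerate}
\item $X$ is a $\QQ$-factorial klt Fano variety of dimension $n$ and Picard number one,
\item $(X,\Delta)$ is lc with coefficients in $I$, and
\item $K_X+\Delta\equiv-\gamma K_X$ with $\gamma>0$,
\end{enumerate}
then $\gamma\geq\gamma_0$.
\end{theorema}

Theorem~\ref{t_B}$_0$ is vacuous, and the logic is as follows:
\begin{itemize}
\item Theorem~\ref{t_B}$_{n-1}$ implies Theorem~\ref{t_A}$_n$, see \eqref{l_B-to-A}.
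\item Theorem~\ref{t_C}$_n$ is proved outright, see \S\ref{s_fano}.
\item Theorems~\ref{t_B}$_{n-1}$, \ref{t_A}$_n$ and \ref{t_C}$_n$ imply
Theorem~\ref{t_B}$_n$, see \eqref{l_C-to-B}.
\end{itemize}

\subsection{Sketch of the proof}

For $X=\PP^1$, Theorem~\ref{t_C} says that the positive values of
$\deg(K_X+\Delta)=-2+\sum b_j$, with $b_j\in I$, do not approach zero. In general we also
aim for a contradiction from a log canonical divisor of very small degree, but this
divisor lives on a subvariety of $X$.

Take a sequence of pairs with $\gamma\to0$. Let $M=-mK_X$ be the first multiple of $-K_X$
which defines a birational map. Then $K_X+M$ fails to separate some two very general
points. If we try to separate them by cutting down lc centres, using only very small
multiples of $M$, we must get stuck. This happens at a subvariety $V$ of positive dimension
and bounded $M$-degree, which is either $X$ or an lc centre of a divisor
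$D\sim_\QQ\lambda M$ with $\lambda\to0$, see \eqref{p_centre}.

Let $W$ be the normalisation of $V$. Weil divisors on $X$ restrict to $\QQ$-divisors on
$W$, and we record their denominators in a boundary $\Theta$, just as for the different of
a divisor. Subadjunction on a Kummer cover shows that the degree of $K_W+\Theta$ is at most
that of $(K_X+\Delta+D)|_W$, which tends to zero. On the other hand $V$ moves in a covering
family, and so $K_W+\Theta$ dominates the ample divisor $(K_X+\Delta)|_W$, see
\S\ref{s_adjunction}.

As $|M|$ is birational, the varieties $W_i$ are birational to fibres of one smooth family
$Z\to T$. The ampleness of $K_{X_i}+\Delta_i$ is recorded on the $i$th fibre by a relation
$$
K_Z+\sum_k(1-\alpha_{ik})B_k\equiv\eta_iL,\qquad\eta_i>0,
$$
where $\sum B_k$ has normal crossings and $L$ is nef and big. A numerical relation which
holds on one fibre holds on all of them. The log discrepancies of this pair are linear in
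the vanishing orders of the $B_k$. Dickson's lemma then provides a single index $i_0$ whose
relation, slightly perturbed, bounds $K_{W_i}+\Theta_i$ from below for infinitely many $i$.
For these $i$ the degree of $K_{W_i}+\Theta_i$ is at least $\eta_{i_0}/2$, see
\eqref{p_degree}, and this is the contradiction.

\section{Preliminaries}

\subsection{Notation and Conventions}

We follow \cite{KM98}, but allow real coefficients and write $a(P,X,\Delta)$ for the
\emph{log} discrepancy of a prime divisor $P$ over $X$. If $\Delta$ is not assumed
effective and all log discrepancies are non-negative, we call $(X,\Delta)$ \emph{sub lc}.
An \emph{lc centre} is the centre of a divisor of log discrepancy zero, provided that the
pair is lc at the generic point of this centre. The pair need not be lc elsewhere. We
regard $\Supp G$ as a reduced divisor, and we write $\phi_G$ for the map defined by $|G|$.

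If $U\to X$ is a morphism and $G$ is $\RR$-Cartier, then $G|_U$ denotes the pullback. It is
an actual divisor when the image of $U$ is not contained in $\Supp G$, and a divisor class
otherwise. On a normal projective variety of dimension $d$, the number $G\cdot N^{d-1}$ is
defined for every Weil $\RR$-divisor $G$ and every $\QQ$-Cartier divisor $N$.

When we argue with a sequence we often drop the index. A quantity is then \emph{bounded}
if it has an upper bound independent of the index.

\subsection{Standard results}

We use the negativity lemma \cite[3.39]{KM98}, the vanishing theorems of Kawamata--Viehweg
and Nadel \cite[4.3.1, 9.4.8]{Lazarsfeld04}, and the Hodge inequality
$A^d\,(N^d)^{d-1}\leq(A\cdot N^{d-1})^d$ for nef divisors in dimension $d$
\cite[1.6.1]{Lazarsfeld04}. We also use semicontinuity: for a family of non-zero ideals
$\mathfrak a_t$ and points $w_t$ on a smooth variety, and $c>0$, the set of $t$ with
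$\lct_{w_t}(\mathfrak a_t)<c$ is closed, see \cite[\S9.5.D]{Lazarsfeld04}. The remaining
inputs are the next two theorems. All of these results are older than \cite{HMX14}.

\begin{theorem}[Subadjunction]\label{t_sub}
Let $X$ be a projective klt variety and let $D\geq0$ be a $\QQ$-Cartier $\QQ$-divisor. Let
$V$ be an lc centre of $(X,D)$ of dimension $d\geq1$, with normalisation $W$.

Then $K_W\cdot N^{d-1}\leq(K_X+D)|_W\cdot N^{d-1}$ for every ample $\QQ$-divisor $N$ on $W$.
\end{theorem}

This is a numerical form of Kawamata's theorem \cite{Kawamata98}. After an arbitrarily
small perturbation of $D$ there is only one divisor of log discrepancy zero over the generic
point of $V$, and then $(K_X+D+A)|_W-K_W$ is $\QQ$-linearly equivalent to an effective
divisor for every ample $\QQ$-divisor $A$, see \cite[8.6.1, 8.7.1]{Kollar07}. A version
which needs no perturbation is contained in \cite[1.2]{FH23}.

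\begin{theorem}\label{t_mmp}
Let $(X,\Delta)$ be a quasi-projective lc pair.
\begin{enumerate}
\item There is a projective birational morphism $\pi\colon Y\to X$, called a \emph{dlt
modification}, such that $Y$ is $\QQ$-factorial, $(Y,\Gamma)$ is dlt and
$K_Y+\Gamma=\pi^*(K_X+\Delta)$. Here $\Gamma$ is the strict transform of $\Delta$ plus the
reduced exceptional divisor.
\item If $(X,\Delta)$ is projective, $\QQ$-factorial and dlt, and $K_X+\Delta$ is not
pseudo-effective, then some $(K_X+\Delta)$-MMP ends with a Mori fibre space.
\item If $(X,\Delta=S+\sum b_jB_j)$ is $\QQ$-factorial and dlt, where $S$ and the $B_j$ are
distinct prime divisors, then $S$ is normal and $(K_X+\Delta)|_S=K_S+\Phi$, where $(S,\Phi)$
is lc. The coefficient in $\Phi$ of a prime divisor $P$ has the form
$$
1-\frac{1-\sum k_jb_j}{r},
$$
where $r\geq1$ and $k_j\geq0$ are integers, and $k_j\geq1$ if $P\subset B_j$.
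\end{enumerate}
\end{theorem}

Part (1) is due to Hacon, see \cite[3.1]{KK10} and \cite[10.4]{Fujino11}. Part (2) is
\cite[1.3.3]{BCHM10}, applied after adding a small ample divisor. Part (3) is due to
Shokurov, see \cite[\S\S16--17]{Kollaretal}.

\subsection{DCC sets}

A subset of $\RR_{\geq0}$ satisfies the DCC if and only if every sequence in it has a
non-decreasing subsequence. The DCC is inherited by the closure of such a set, by the set of
all finite sums of its elements, and by the set of products of elements of two such sets.
For $I\subset[0,1]$ let $D(I)$ consist of $1$ and of the numbers
$$
1-\frac{1-f}{r},
$$
where $r$ is a positive integer and $f\leq1$ is a finite, possibly empty, sum of elements of
$I$. This expression is non-decreasing in both $r$ and $f$, so $D(I)$ is a DCC set whenever
$I$ is.

The next lemma is the combinatorial core of the proof. It rests on Dickson's lemma
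\cite{Dickson13} and is close in spirit to \cite{Maclagan01}. Taking a pointwise limit of
coefficients is also the first move in \cite[\S5]{HMX13}. For $\tau\in\ZZ_{\geq0}^s$ let
$|\tau|$ be the sum of the entries.

\begin{lemma}\label{l_dickson}
Let $J\subset[0,1]$ be a DCC set and let $\mathsf T=\ZZ_{\geq0}^s\setminus\{0\}$. Suppose
given a sequence of functions $\theta_i\colon\mathsf T\to J$ and of vectors
$\alpha_i\in\RR_{\geq0}^s$ such that
$$
\alpha_i\cdot\tau+\theta_i(\tau)\geq1\qquad\text{for all $i$ and all $\tau\in\mathsf T$.}
$$

Then there is an index $i_0$ such that, for every $\epsilon>0$, there are infinitely many
$i$ with
$$
\alpha_{i_0}\cdot\tau+\epsilon|\tau|+\theta_i(\tau)\geq1\qquad\text{for all $\tau\in\mathsf T$.}
$$
\end{lemma}
\begin{proof}
By a diagonal argument we may pass to a subsequence so that, for each $\tau$, the sequence
$\theta_i(\tau)$ is eventually non-decreasing. Call its limit $\theta(\tau)\in\overline J$.

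Write $\sigma\preceq\tau$ if $\sigma\leq\tau$ in every entry and
$\theta(\sigma)\leq\theta(\tau)$. As $\ZZ_{\geq0}$ and $\overline J$ are DCC sets, every
sequence in $\mathsf T$ has a subsequence which is non-decreasing for $\preceq$. Hence there
is a finite set $\mathsf T_0\subset\mathsf T$ such that every $\tau$ satisfies
$\sigma\preceq\tau$ for some $\sigma\in\mathsf T_0$. Indeed, otherwise we could choose a
sequence in which no term dominates an earlier one.

Pick $i_0$ so that $\theta_{i_0}\leq\theta$ on $\mathsf T_0$. For $\tau$ and $\sigma$ as
above,
$$
\alpha_{i_0}\cdot\tau+\theta(\tau)\geq\alpha_{i_0}\cdot\sigma+\theta_{i_0}(\sigma)\geq1.
$$
The required inequality is trivial if $\epsilon|\tau|\geq1$. Only finitely many $\tau$
remain, and for large $i$ all of them satisfy $\theta_i(\tau)\geq\theta(\tau)-\epsilon$.
\end{proof}

\section{Adjunction}\label{s_adjunction}

In this section $X$ is a $\QQ$-factorial klt Fano variety of dimension $n$ and Picard number
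one, and $(X,\Delta)$ is lc with coefficients in $I$. Let $\Delta_1,\dots,\Delta_p$ be the
components of $\Delta$. Fix a rational $n$-form $\omega\neq0$ and put $K_X=\divi\omega$. Let
$X^\circ$ be the set of smooth points outside the supports of $K_X$ and $\Delta$.

\begin{definition}\label{d_theta}
Let $V$ be a subvariety of dimension $d\geq1$ which meets $X^\circ$, and let $W$ be its
normalisation. For a prime divisor $P$ on $W$, let $r_P$ be the least common denominator of
the coefficients of $P$ in the $\QQ$-divisors $K_X|_W$, $\Delta_1|_W,\dots,\Delta_p|_W$.
Define a divisor $\Theta$ on $W$ by
$$
\mult_P\Theta=\min\Bigl\{1,\ 1-\frac1{r_P}+\mult_P(\Delta|_W)\Bigr\}.
$$
\end{definition}

Each $r_P\mult_P(\Delta_j|_W)$ is a non-negative integer, so the coefficients of $\Theta$ lie
in $D(I)$. We now bound $K_W+\Theta$ from above and from below.

\begin{lemma}\label{l_upper}
Let $D\geq0$ be a $\QQ$-divisor on $X$, and suppose that $V$ is either $X$ or an lc centre
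of $(X,D)$.

Then for every ample $\QQ$-divisor $N$ on $W$,
$$
(K_W+\Theta)\cdot N^{d-1}\leq(K_X+\Delta+D)|_W\cdot N^{d-1}.
$$
\end{lemma}
\begin{proof}
If $V=X$ then $\Theta=\Delta$ and the claim is clear. Otherwise put $G_0=-K_X$ and
$G_j=\Delta_j$ for $j\geq1$. These divisors are ample. Choose $l$ so that every $lG_j$ is a
very ample Cartier divisor, choose general members
$$
R_j=lG_j+\divi f_j\in|lG_j|,
$$
and put $R=\sum R_j$. By Bertini, $(X,(1-\frac1l)R)$ is klt, and the divisors $R$ and $R|_W$
are reduced and share no component with any $G_j$, respectively any $G_j|_W$. The $f_j$ are
units at the generic point of $V$.

Let $\pi\colon X'\to X$ be the normalisation of $X$ in the field obtained by adjoining
$l$th roots of all the $f_j$. In such a Kummer extension, the ramification index over a
divisorial valuation $v$ is the least common denominator of the numbers $v(f_j)/l$. Thus
$$
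K_{X'}=\pi^*\bigl(K_X+(1-\tfrac1l)R\bigr),
$$
and $X'$ is klt. As $\pi$ is \'etale over the generic point of $V$, a subvariety $V'$ lying
over $V$ is an lc centre of $(X',\pi^*D)$, and its function field is obtained from that of
$V$ by adjoining $l$th roots of the $f_j|_V$. Let $\pi_W\colon W'\to W$ be the induced map
of normalisations. By the same rule its ramification index is $l$ over the components of
$R|_W$, for which $r_P=1$, and it is $r_P$ over every other prime divisor $P$. So
$$
K_{W'}=\pi_W^*\Bigl(K_W+(1-\tfrac1l)R|_W+\sum_P(1-\tfrac1{r_P})P\Bigr).
$$
Apply \eqref{t_sub} to $V'$ and $\pi_W^*N$, and divide by the degree of $\pi_W$. The terms
involving $R$ cancel, leaving
$$
\Bigl(K_W+\sum_P(1-\tfrac1{r_P})P\Bigr)\cdot N^{d-1}\leq(K_X+D)|_W\cdot N^{d-1}.
$$
Now add $\Delta|_W\cdot N^{d-1}$ to both sides.
\end{proof}

\begin{lemma}\label{l_lower}
There is a countable union $\mathfrak Z\supset X\setminus X^\circ$ of proper closed subsets of
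$X$ with the following property.

If $V\not\subset\mathfrak Z$, then there are a resolution $\psi\colon U\to W$ and a sub lc
pair $(U,\Xi)$ such that
\begin{enumerate}
\item $K_U+\Xi\equiv(K_X+\Delta)|_U$,
\item $\psi_*\Xi\leq\Theta$, and
\item $\mult_P\psi_*\Xi$ is an integer whenever $P$ is not a component of $\Theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
The Hilbert scheme of $X$ has countably many components. By resolution of singularities,
generic smoothness and noetherian induction, there are therefore countably many smooth
projective morphisms $\mathcal U\to T$ of smooth varieties, each with a morphism
$h\colon\mathcal U\to X$, such that
\begin{itemize}
\item every subvariety meeting $X^\circ$ is the birational image of a fibre of one of them,
\item $E=h^{-1}(X\setminus X^\circ)$ is a divisor with simple normal crossings over $T$, and
\item if $h$ is dominant, then it is smooth at the generic point of every fibre.
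\end{itemize}
Let $\mathfrak Z$ be the union of $X\setminus X^\circ$ and the closures of the images of those
$h$ which are not dominant.

Suppose that $V\not\subset\mathfrak Z$ is the birational image of $U=\mathcal U_t$, and let
$\psi\colon U\to W$ be the induced morphism. At a general point $u\in U$ the differential of
$h$ is surjective, and it is injective on the tangent space of $U$. Replacing $T$ by a
suitable smooth locally closed subvariety of dimension $n-d$ through $t$, we may assume that
$h$ is \'etale at $u$. Put
$$
K_{\mathcal U}=\divi(h^*\omega),\qquad\Xi_0'=h^*K_X-K_{\mathcal U},\qquad\Xi'=\Xi_0'+h^*\Delta.
$$
None of these divisors passes through $u$, so they restrict to divisors $K_U$, $\Xi_0$ and
$\Xi$ on $U$. The normal bundle of $U$ is trivial, so the integral divisor $K_U$ is a
canonical divisor. This gives (1).

Under a dominant generically finite morphism, log discrepancies are multiplied by
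ramification indices, cf.\ \cite[5.20]{KM98}. As $X$ is klt and $(X,\Delta)$ is lc, the
coefficients of $\Xi_0'$ are less than one and those of $\Xi'$ are at most one. Outside $E$
both divisors are $\leq0$, since $h^*\omega$ is regular there. Hence $\Xi_0\leq\beta E|_U$ for
some $\beta<1$, and $\Xi\leq E|_U$. As $E|_U$ is reduced with simple normal crossings,
$(U,\Xi)$ is sub lc.

The coefficient of $P$ in $\psi_*\Xi_0=K_X|_W-\psi_*K_U$ lies in $\frac1{r_P}\ZZ$ and is less
than one, so it is at most $1-\frac1{r_P}$. Since $\psi_*\Xi=\psi_*\Xi_0+\Delta|_W$ has
coefficients at most one, we get (2). If $P$ is not a component of $\Theta$, then $r_P=1$ and
$P$ is not a component of $\Delta|_W$. This gives (3).
\end{proof}

The conclusions of \eqref{l_lower} persist if we replace $U$ by a higher resolution and
$K_U+\Xi$ by its pullback.

\section{Global to local}\label{s_local}

\begin{lemma}\label{l_B-to-A}
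Theorem~\ref{t_B}$_{n-1}$ implies Theorem~\ref{t_A}$_n$.
\end{lemma}
\begin{proof}
Suppose that $c_i=\lct(X_i,\Delta_i;M_i)$ is a strictly increasing sequence of positive
elements of $\Lct_n(I,J)$. We may assume that each $X_i$ is affine. The coefficients of all
the divisors $\Delta_i+c_iM_i$, together with $1$, form a DCC set $I'$. Let $I_0$ be the
finite set given by Theorem~\ref{t_B}$_{n-1}$ for $D(I')$, together with $1$.

Drop the index $i$. We claim that some component of $M$ has a coefficient $b$ in
$\Delta+cM$ for which
\begin{equation}\label{e_coefficient}
1-\frac{1-f-kb}{r}\in I_0,\tag{$*$}
\end{equation}
where $r$ and $k$ are positive integers and $f$ is a finite sum of elements of $I'$.

Let $\pi\colon Y\to X$ be a dlt modification, with $K_Y+\Gamma=\pi^*(K_X+\Delta+cM)$. Write
$\pi^*M=M'+G$, where $M'$ is the strict transform and $G\geq0$ is exceptional. As $c$ is the
threshold, the support of $\pi^*M$ contains an lc centre of $(Y,\Gamma)$. If $G=0$, this centre
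lies in a component of $M'$. That component has coefficient one in $\Gamma$, because
$(Y,\Gamma)$ is dlt, and so \eqref{e_coefficient} holds with $b=r=k=1$ and $f=0$.

Suppose that $G\neq0$, and let $\xi$ be a generic point of $\pi(\Supp G)$. Then $M'$ meets $G$
over $\xi$. Otherwise they would be disjoint over a neighbourhood of $\xi$. Since $M'+G$ is
numerically trivial over $X$, the divisor $G$ would be nef over this neighbourhood,
contradicting the negativity lemma. As $Y$ is $\QQ$-factorial, we conclude that some component
$S$ of $G$ contains a prime divisor $P\subset S\cap\Supp M'$ which dominates
$\pi(S)=\overline{\{\xi\}}$.

Write $(K_Y+\Gamma)|_S=K_S+\Phi$, and let $F$ be a general fibre of the Stein factorisation
of $S\to\pi(S)$. Then $(F,\Phi|_F)$ is a projective lc pair of dimension at most $n-1$, and
$K_F+\Phi|_F\equiv0$. By (3) of \eqref{t_mmp} its coefficients lie in $D(I')$, and hence in
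$I_0$. One of them is $\mult_P\Phi$, which has the form in \eqref{e_coefficient}. This proves
the claim.

Now $b_i=a_i+c_ij_i$ with $a_i\in I\cup\{0\}$ and $j_i\in J$. Pass to a subsequence along
which $a_i$, $j_i$, $r_i$, $k_i$ and $f_i$ are all non-decreasing. Then $b_i$ is strictly
increasing, so the non-negative numbers $1-f_i-k_ib_i$ are strictly decreasing. The numbers
in \eqref{e_coefficient} are therefore strictly increasing, which is impossible as $I_0$ is
finite.
\end{proof}

\section{Centres of bounded degree}\label{s_centres}

We begin with the cutting step of Angehrn and Siu.

\begin{lemma}\label{l_cut}
Let $X$ be a $\QQ$-factorial projective variety and let $D\geq0$ be a $\QQ$-divisor. Let $V$
be an lc centre of $(X,D)$ of dimension $d\geq1$, and let $z\in V$ be a smooth point of $X$.
Let $A$ be an ample $\QQ$-divisor with $A^d\cdot V>d^d$.

Then for some $k\geq2$ there is a non-empty linear system $\mathfrak d\subset|kA|$, whose base
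locus is a proper subset of $V$, such that $(X,D+\frac1kG)$ is not lc at $z$ for any
$G\in\mathfrak d$.
\end{lemma}
\begin{proof}
Choose $k\geq2$ so that $kA$ is Cartier, $\mathcal I_V(kA)$ is globally generated, every
section of $kA|_V$ lifts to $X$, and $h^0(V,kA|_V)>\binom{kd+d}{d}$. For a non-zero section
$s$ of $kA|_V$, let $\mathfrak a_s\subset\OO_X$ be the ideal of the subscheme
$\{s=0\}\subset V$. Then $\mathfrak a_s(kA)$ is globally generated. It suffices to find $s$
such that $(X,D+\frac1k\mathfrak a_s)$ is not lc at $z$, since we may then take
$\mathfrak d=|\mathfrak a_s(kA)|$.

First let $w$ be a general point of $V$. By the choice of $k$ some $s\neq0$ vanishes to order
at least $kd+1$ at $w$. Take a log resolution of $(X,D)$ with a divisor $E$ of log
discrepancy zero and centre $V$. As $w$ is general, there is a point of $E$ over $w$ at which
$E\to V$ is smooth and which lies on no other component of the crepant boundary. Near this
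point choose part of a coordinate system $u_0,\dots,u_d$, so that $E=\{u_0=0\}$ and
$u_1,\dots,u_d$ restrict on $E$ to the pullbacks of coordinates of $V$ at $w$. The pullback of
$\mathfrak a_s$ is contained in
$$
(u_0)+(u_1,\dots,u_d)^{kd+1}.
$$
The monomial valuation with weights $(kd+1,1,\dots,1)$ has centre $w$ on $X$, log
discrepancy $d$ for $(X,D)$, and value at least $kd+1$ on $\mathfrak a_s$. So
$(X,D+\frac1k\mathfrak a_s)$ is not lc at $w$.

Let $V^\circ$ be the set of points of $V$ at which $X$ is smooth, and let $\PP$ be the
projective space of sections of $kA|_V$. The set of $(w,[s])\in V^\circ\times\PP$ such that
$(X,D+\frac1k\mathfrak a_s)$ is not lc at $w$ is closed. This is semicontinuity for the ideals
$\OO_X(-klD)\,\mathfrak a_s^l$, where $lD$ is Cartier. The image of this set in $V^\circ$ is
closed and dense, so it contains $z$.
\end{proof}

\begin{proposition}\label{p_centre}
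Let $X_i$ be a sequence of $\QQ$-factorial projective varieties of dimension $n\geq1$, with
ample integral Weil divisors $M_i$ and smooth points $x_i\neq y_i$. Suppose that no section of
$K_{X_i}+M_i$ vanishes at exactly one of $x_i$ and $y_i$.

Then, after passing to a subsequence, there are subvarieties $V_i$ of a fixed dimension
$d\geq1$ and $\QQ$-divisors $0\leq D_i\sim_\QQ\lambda_iM_i$ such that
\begin{enumerate}
\item $V_i$ contains $x_i$ or $y_i$,
\item $V_i$ is either $X_i$ or an lc centre of $(X_i,D_i)$, and
\item $\lambda_i\to0$ and $M_i^d\cdot V_i$ is bounded.
\end{enumerate}
\end{proposition}
\begin{proof}
If $M^n$ is bounded along a subsequence, take $V=X$ and $D=0$. So assume that $M^n\to\infty$.

Call a $\QQ$-divisor $D\geq0$ \emph{admissible} if $(X,D)$ is klt at neither $x$ nor $y$, and
the set $S(D)\subset\{x,y\}$ of points at which it is lc is non-empty. Let $e(D)$ be the
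largest dimension of a component of the non-klt locus which meets $S(D)$.

As $M^n\to\infty$, there are effective divisors $\QQ$-linearly equivalent to $\lambda M$, with
$\lambda\to0$, of multiplicity at least $n$ at both $x$ and $y$. Multiplying by the larger of
the thresholds at $x$ and $y$ makes them admissible. Among all subsequences and all choices of
admissible divisors $D\sim_\QQ\lambda M$ with $\lambda\to0$ and $e(D)$ constant, take one for
which $e(D)$ is smallest. We may assume that $\lambda<1$. For each $z\in S(D)$ choose a
component $V_z$ of the non-klt locus through $z$. It is an lc centre, of dimension
$d_z\leq e(D)$.

We check that $d_z\geq1$. Let $\mu\colon Y\to X$ be a resolution which is an isomorphism over
the smooth locus, and put
$$
D_Y=\mu^*D+\lceil\mu^*M\rceil-\mu^*M.
$$
Then $\lceil\mu^*M\rceil-D_Y$ is nef and big, so Nadel vanishing gives
$$
H^1\bigl(Y,\OO_Y(K_Y+\lceil\mu^*M\rceil)\otimes\mathcal J(D_Y)\bigr)=0.
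$$
The zero locus of the multiplier ideal $\mathcal J(D_Y)$ contains $x$ and $y$. If $d_z=0$, then
$z$ is an isolated point of this locus, so some section of $K_Y+\lceil\mu^*M\rceil$ is non-zero
at $z$ and vanishes at the other point. Its pushforward to $X$ contradicts the hypothesis.

If $\min_zM^{d_z}\cdot V_z$ is bounded along a subsequence, we are done. Otherwise there are
positive rational numbers $t\to0$ such that $(tM)^{d_z}\cdot V_z>n^n$ for all $z\in S(D)$.
Apply \eqref{l_cut} to each $V_z$ with $A=tM$, to get linear systems
$\mathfrak d_z\subset|k_ztM|$. Choose general members $G_z\in\mathfrak d_z$ and put
$G=\sum_zG_z/k_z$. For a small rational $\delta>0$:
\begin{itemize}
\item at each point of $S(D)$, the pair $(X,(1-\delta)D)$ is klt and the pair
$(X,(1-\delta)D+G)$ is not lc;
\item at the point of $\{x,y\}\setminus S(D)$, if there is one, $(X,(1-\delta)D)$ is not lc.
\end{itemize}
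Let $c\in(0,1)$ be the largest of the thresholds of $G$ with respect to $(X,(1-\delta)D)$ at
the points of $S(D)$. Then $D'=(1-\delta)D+cG$ is admissible and $S(D')\subset S(D)$. By
Bertini's theorem on a log resolution of $(X,D)$, the non-klt locus of $(X,D')$ near $S(D)$ is
contained in the union of the base loci of the $\mathfrak d_z$. Hence $e(D')<e(D)$. But
$D'\sim_\QQ\lambda'M$ with $\lambda'\leq\lambda+2t\to0$, contradicting the choice of $D$.
\end{proof}

\section{Birational boundedness}\label{s_bounded}

In this section $\psi\colon U\to W$ is a projective resolution of a normal projective variety
of dimension $d\geq1$, and $N$ is an ample $\QQ$-divisor on $W$. For a divisor $G$ on $W$ we
put $\deg G=G\cdot N^{d-1}$. We also write $N$ for its pullback to any higher model.

\begin{proposition}\label{p_degree}
Let $d$ and $C$ be positive integers and let $J\subset[0,1]$ be a DCC set. Then there is a
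constant $c>0$ such that $\deg(K_W+\Theta)\geq c$ whenever
\begin{enumerate}
\item $H$ is a base point free divisor on $U$, $\phi_H$ is birational, and $N-H$ is
pseudo-effective,
\item $(U,\Lambda)$ is sub lc and $K_U+\Lambda\equiv\eta H$ for some $\eta>0$,
\item $\Theta\geq\psi_*\Lambda$ is a divisor on $W$ with coefficients in $J$, and
\item $N^d\leq C$ and $\deg\Supp\psi_*\Lambda\leq C$.
\end{enumerate}
\end{proposition}

The point is that $c$ does not depend on $\eta$.

\begin{proof}
We may assume that $J$ contains $0$ and $1$. Suppose that there is a sequence of such data
with $\deg(K_{W_i}+\Theta_i)<1/i$. In particular $\deg K_W\leq1$. As $H$ and $N$ are nef and
$N-H$ is pseudo-effective,
$$
1\leq H^d\leq H\cdot N^{d-1}\leq N^d\leq C.
$$
Let $\Sigma$ be the sum of those components of $\Lambda$ which are not contracted by $\phi_H$.

\medskip
\textbf{Step 1:} We bound $\Sigma\cdot H^{d-1}$.

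For this step we may blow up $U$ and replace $\Sigma$ by its strict transform, and so assume
that $\Sigma$ is smooth. The divisor $H$ is nef and big on $U$ and on every component of
$\Sigma$. By Kawamata--Viehweg vanishing on $U$ and on $\Sigma$, the polynomial
$Q(t)=\chi(\Sigma,K_\Sigma+tH|_\Sigma)$ satisfies
$$
0\leq Q(t)\leq h^0(U,K_U+\Sigma+tH)
$$
for all integers $t\geq1$. Its $(d-1)$st finite difference is $\Sigma\cdot H^{d-1}$. Computing
this from the values at $t=1,\dots,d$, we get
$$
\Sigma\cdot H^{d-1}\leq2^{d-1}h^0(U,K_U+\Sigma+dH).
$$
We may assume that the right hand side is non-zero. Then $G=K_U+\Sigma+(d+1)H$ defines a
birational map, and it is enough to bound $h^0(U,G)$. Let $G'$ be the moving part of $|G|$ on
a model where it is free. The image of $\phi_G$ is a non-degenerate variety of degree
$(G')^d$, so $h^0(U,G)\leq(G')^d+d$. By the Hodge inequality,
$$
(G')^d\leq(G'\cdot N^{d-1})^d\leq(\deg\psi_*G)^d\leq\bigl(1+(d+2)C\bigr)^d.
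$$

\medskip
\textbf{Step 2:} We put the varieties in one family.

Let $\overline U_i$ and $\overline\Sigma_i$ be the images of $U_i$ and $\Sigma_i$ under
$\phi_{H_i}$. They have bounded degree and lie in $\PP^{C+d}$, so they belong to a family of
finite type. We resolve generic fibres, stratify the base, make a finite base change and pass
to a subsequence. This gives a smooth projective morphism $Z\to T$ to a smooth connected
variety, a line bundle $L$ and a reduced divisor $B=B_1+\dots+B_s$ on $Z$, and points
$t_i\in T$, such that
\begin{itemize}
\item $B$ has simple normal crossings over $T$, and each $B_k$ has irreducible fibres,
\item the fibre $Z_i$ over $t_i$ has a birational morphism to $\overline U_i$, under which
$\OO(1)$ pulls back to $L$ and $Z_i\setminus B$ maps isomorphically onto an open subset of
$\overline U_i\setminus\overline\Sigma_i$, and
\item for a fixed integer $l>0$, the class $lL-B$ is effective on every fibre.
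\end{itemize}
The last condition is arranged during the stratification, using that $L$ is big on the
generic fibre. We keep the names $L$, $B$ and $B_k$ for the restrictions to a fibre. For
$\alpha\in\RR^s$ put
$$
\Gamma(\alpha)=\sum_k(1-\alpha_k)B_k.
$$

Let $p\colon Y\to U_i$ and $q\colon Y\to Z_i$ be a common resolution, so that $p^*H_i\sim q^*L$.
The divisor $p^*(K_{U_i}+\Lambda_i)\equiv\eta_iq^*L$ is numerically trivial over $Z_i$. By the
negativity lemma it is the pullback of its pushforward $K_{Z_i}+\Gamma_i$. Thus $(Z_i,\Gamma_i)$
and $(U_i,\Lambda_i)$ have the same log discrepancies. A prime divisor on $Z_i$ which is not in
$B$ corresponds to a divisor on $U_i$ which is not contracted by $\phi_{H_i}$ and is not in
$\Sigma_i$. Hence $\Gamma_i$ is supported on $B$. So $\Gamma_i=\Gamma(\alpha_i)$ for some
$\alpha_i\in\RR_{\geq0}^s$, and
\begin{equation}\label{e_relation}
K_{Z_t}+\Gamma(\alpha_i)\equiv\eta_iL\tag{$\dagger$}
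\end{equation}
for $t=t_i$. An $\RR$-divisor on $Z_t$ is numerically trivial exactly when its class in
$H^2(Z_t,\RR)$ vanishes, and these groups form a local system on $T$. Therefore
\eqref{e_relation} holds for every $t\in T$.

\medskip
\textbf{Step 3:} We compare different fibres.

View a prime divisor $P$ on $W_i$ as a divisor over $Z_i$, and put
$$
\nu(P)=a(P,Z_i,B)\in\ZZ_{\geq0},\qquad
\tau(P)=(\ord_PB_1,\dots,\ord_PB_s)\in\ZZ_{\geq0}^s.
$$
For every $\alpha$ we have
$$
a(P,Z_i,\Gamma(\alpha))=\nu(P)+\alpha\cdot\tau(P).
$$
If $\nu(P)=0$ then $\tau(P)\neq0$. For $\tau\neq0$, let $\theta_i(\tau)\in J$ be the smallest
value of $\mult_P\Theta_i$ among the prime divisors $P$ on $W_i$ with $\nu(P)=0$ and
$\tau(P)=\tau$. If there is no such divisor, let $\theta_i(\tau)=1$. For such a divisor $P$,
hypothesis (3) gives
$$
\alpha_i\cdot\tau=a(P,U_i,\Lambda_i)\geq1-\mult_P\Theta_i.
$$
So $\alpha_i\cdot\tau+\theta_i(\tau)\geq1$ for all $\tau\neq0$.

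Let $i_0$ be the index given by \eqref{l_dickson}, and put
$$
\epsilon=\frac{\eta_{i_0}}{2l},\qquad\Gamma'=\Gamma(\alpha_{i_0})-\epsilon B.
$$
For infinitely many $i$, every prime divisor $P$ on $W_i$ satisfies
$$
a(P,Z_i,\Gamma')=\nu(P)+\alpha_{i_0}\cdot\tau(P)+\epsilon|\tau(P)|\geq1-\mult_P\Theta_i.
$$
Indeed this is \eqref{l_dickson} if $\nu(P)=0$, and it is trivial if $\nu(P)\geq1$. In other
words,
$$
K_{W_i}+\Theta_i\geq\psi_*p_*q^*(K_{Z_i}+\Gamma').
$$
On the other hand, \eqref{e_relation} for the index $i_0$ and the fibre $Z_i$ gives
$$
K_{Z_i}+\Gamma'\equiv\frac{\eta_{i_0}}2L+\epsilon(lL-B).
$$
As $lL-B$ is effective and $N_i$ is nef, it follows that
$$
\frac1i>\deg(K_{W_i}+\Theta_i)\geq\frac{\eta_{i_0}}2\,H_i\cdot N_i^{d-1}\geq\frac{\eta_{i_0}}2
$$
for infinitely many $i$, a contradiction.
\end{proof}

\section{Fano varieties}\label{s_fano}

\begin{proof}[Proof of Theorem~\ref{t_C}]
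Suppose that there is a sequence of pairs $(X,\Delta)$ as in the theorem with $\gamma\to0$.
Let $m$ be the smallest positive integer such that $\phi_{-mK_X}$ is birational. Fix $K_X$ as
in \S\ref{s_adjunction}, and put $M=-mK_X$ and $\eta=\gamma/m$. Then
$$
K_X+\Delta\equiv\eta M,\qquad\eta>0,\qquad\eta\to0.
$$

\medskip
\textbf{Step 1:} We choose a centre.

Enlarge the set $\mathfrak Z$ of \eqref{l_lower} by a proper closed subset outside which $|M|$
is free and $\phi_M$ is an embedding. By the choice of $m$, the system
$|K_X+M|=|-(m-1)K_X|$ does not define a birational map. So there are points $x\neq y$ outside
$\mathfrak Z$ such that no section of $K_X+M$ vanishes at exactly one of them. If the system is
empty, any two points will do. Otherwise take two points of a very general fibre of
$\phi_{K_X+M}$, outside $\mathfrak Z$ and the base locus.

Apply \eqref{p_centre} to get $V\not\subset\mathfrak Z$ of dimension $d\geq1$ and
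$D\sim_\QQ\lambda M$. Let $W$ be the normalisation of $V$, let $\Theta$ be the divisor of
\eqref{d_theta}, and measure degrees on $W$ by $N=M|_W$. Then $N^d$ is bounded, and
\eqref{l_upper} gives
\begin{equation}\label{e_small}
\deg(K_W+\Theta)\leq(\eta+\lambda)N^d\longrightarrow0.\tag{$\ddagger$}
\end{equation}
We will contradict this by checking the hypotheses of \eqref{p_degree}, with $J=D(I)$.

\medskip
\textbf{Step 2:} We check (1--3) of \eqref{p_degree}.

Let $\psi\colon U\to W$ and $\Xi$ be given by \eqref{l_lower}. We may assume that $\phi_M$
induces a morphism on $U$. This morphism is birational, as $V\not\subset\mathfrak Z$. The
members of $|M|$ which do not contain $V$ pull back to effective $\QQ$-divisors on $U$, each
differing from $M|_U$ by a principal divisor. Let $F\geq0$ be their fixed part, that is, their
coefficientwise minimum. Then
$$
H=M|_U-F
$$
is an integral base point free divisor, and $\phi_H$ is birational. Put $\Lambda=\Xi-\eta F$.
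The pair $(U,\Lambda)$ is sub lc, $K_U+\Lambda\equiv\eta H$, and
$\psi_*\Lambda\leq\psi_*\Xi\leq\Theta$.

\medskip
\textbf{Step 3:} We check (4) of \eqref{p_degree}.

Let $\delta$ be the smallest positive element of $D(I)$. We claim that
$$
\Supp\psi_*\Lambda\leq\frac1\delta\Theta+(\Theta-\psi_*\Xi)+\psi_*F.
$$
All three terms on the right are effective, and the first takes care of the components of
$\Theta$. Let $P$ be any other component of $\psi_*\Lambda$. Then $r_P=1$, so the coefficient
of $P$ in $\psi_*F=-mK_X|_W-\psi_*H$ is an integer. Its coefficient in $\Theta-\psi_*\Xi$ is
also an integer, by (3) of \eqref{l_lower}. These two non-negative integers are not both zero,
and the claim follows.

It remains to bound the degrees of the three terms. We have $\deg\psi_*F\leq N^d$, and
$$
\deg(\Theta-\psi_*\Xi)=\deg(K_W+\Theta)-\eta N^d\leq\lambda N^d.
$$
Finally, $d+1$ general sections of $H$ define a generically finite morphism $U\to\PP^d$, whose
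ramification divisor lies in $|K_U+(d+1)H|$. Thus $-\deg K_W\leq(d+1)N^d$, and so
$$
\deg\Theta\leq(\eta+\lambda+d+1)N^d.
$$

Now \eqref{p_degree} bounds $\deg(K_W+\Theta)$ from below by a positive constant,
contradicting \eqref{e_small}.
\end{proof}

\section{Numerically trivial log pairs}\label{s_trivial}

\begin{lemma}\label{l_C-to-B}
Theorems~\ref{t_B}$_{n-1}$, \ref{t_A}$_n$ and \ref{t_C}$_n$ imply Theorem~\ref{t_B}$_n$.
\end{lemma}
\begin{proof}
We may assume that $1\in I$. If Theorem~\ref{t_B}$_n$ fails, there are $n$-dimensional pairs
$(X_i,\Delta_i)$ as in its statement, and components $B_i$ of $\Delta_i$ whose coefficients
$b_i>0$ are strictly increasing. By (1) of \eqref{t_mmp} we may assume that these pairs are
$\QQ$-factorial and dlt.

The divisor $K_X+\Delta-bB\equiv-bB$ is not pseudo-effective, so it has an MMP ending with a
Mori fibre space. Every step is $(K_X+\Delta)$-trivial and $B$-positive. Therefore the pair
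$(X,\Delta)$ stays lc, $K_X+\Delta$ stays numerically trivial, and $B$ is not contracted. So we
may assume that $X$ is $\QQ$-factorial and klt, and that there is a Mori fibre space
$X\to T$ on which $B$ is relatively ample.

If $\dim T>0$, then $b$ is a coefficient of the restriction of $\Delta$ to a general fibre. By
Theorem~\ref{t_B}$_{n-1}$ this happens for only finitely many $i$. So we may assume that $X$ is
a Fano variety of Picard number one.

We have $\lct(X,\Delta-bB;B)\geq b$, and by Theorem~\ref{t_A}$_n$ equality holds for only
finitely many $i$. Discarding these, we may choose $b_i<b_i'<b_{i+1}$ so that
$$
(X_i,\ \Delta_i'=\Delta_i+(b_i'-b_i)B_i)
$$
is lc. The coefficients of the $\Delta_i'$ lie in the DCC set $I\cup\{b_1',b_2',\dots\}$. As
$-K_{X_i}\equiv\Delta_i\geq b_iB_i$, we have
$$
K_{X_i}+\Delta_i'\equiv(b_i'-b_i)B_i\equiv-\gamma_iK_{X_i},
\qquad\text{where}\qquad0<\gamma_i\leq\frac{b_{i+1}-b_i}{b_i}.
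$$
Hence $\gamma_i\to0$, contradicting Theorem~\ref{t_C}$_n$.
\end{proof}

\section{Proof of Theorems}\label{s_theorems}

\begin{proof}[Proof of \eqref{t_lct} and \eqref{t_num}]
Theorem~\ref{t_C} holds in every dimension by \S\ref{s_fano}. So Theorems~\ref{t_A} and
\ref{t_B} follow from \eqref{l_B-to-A} and \eqref{l_C-to-B} by induction on $n$. This proves
both statements over $\CC$.

Over another algebraically closed field of characteristic zero, a counterexample to either
statement consists of countably many varieties and divisors. These, together with their log
resolutions, are defined over a countable algebraically closed subfield, which embeds in
$\CC$. Coefficients, log canonical thresholds and numerical triviality are unchanged by
extensions of algebraically closed fields, so we would get a counterexample over $\CC$.
\end{proof}

\begin{proof}[Proof of \eqref{t_fano}]
By Theorem~\ref{t_C} we have $\Delta\equiv-(1+\gamma)K_X$ with $\gamma\geq\gamma_0$. Any
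$\epsilon>0$ with $(1-\epsilon)(1+\gamma_0)>1$ will do.
\end{proof}

\end{document}
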